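\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\dd}{\,\mathrm{d}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}

\title[Analytic shear flows]{Spectrum and large time asymptotics of the Euler equation linearized at an arbitrary analytic shear flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The two-dimensional Euler equation is linearized at a non-constant real analytic shear flow in a channel or on a torus. No monotonicity, nondegeneracy or spectral condition is imposed. It is proved that the linearized operator has finitely many eigenvalues and that, apart from a finite rank term, the evolution grows at most as a power of time. Inviscid damping is established for sufficiently smooth data in a subspace of finite codimension. The velocity decays as $t^{-1}$ if all critical points of the flow are interior and nondegenerate. Otherwise the exact rate is $t^{-3/(2m)}$, where $m$ is the highest order of a critical point.
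\end{abstract}

\maketitle

\section{Introduction}

We study small perturbations of a plane parallel flow $(U(y),0)$ of an ideal incompressible fluid. In the linear approximation the vorticity of the perturbation obeys the equation
\begin{equation}\label{euler}
\partial_t\omega+U(y)\partial_x\omega+U''(y)\partial_x\psi=0,\qquad -\Delta\psi=\omega,\qquad x\in\R/2\pi\mathbb Z,\ y\in I .
\end{equation}
Here $I$ is either a circle or a segment, and in the latter case $\psi=0$ at its ends. The velocity of the perturbation is $u=(\partial_y\psi,-\partial_x\psi)$. Let $\cH$ be the space of square summable functions with zero mean in $x$, let $\cH^n$ be its intersection with the Sobolev space $H^n$, and write $\omega(t)=e^{-itL}\omega_0$. \emph{Our only assumption is that $U$ is real analytic on $I$, ends included, and is not constant.}

Classical stability theory looks for normal modes, that is, for eigenvalues of $L$. This leaves two questions: whether the modes are finite in number, and how the rest of the solution behaves. For classes of monotone profiles these were studied in \cite{RS,Fad,Step}. In particular, Stepin \cite{Step} proved finiteness of the set of eigenvalues and derived the time asymptotics. Finiteness and a power bound for the remainder are also known for those special flows which have a conserved quadratic form of finite negative index \cite{LZ}.

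For general non-monotone flows not even a simple description of the possible accumulation points of eigenvalues is available, see \cite[Section 2]{BCJ}. If $U$ is analytic, its regular values can be treated by moving $y$ into the complex plane; a modern account is in \cite{JW}. At a critical value the contour is pinched and this method fails. Our first main result (Theorem \ref{th1} in the text) covers all analytic flows.

\medskip

\textbf{Theorem.} {\it The operator $L$ has finitely many eigenvalues, real ones included, and their root subspaces are finite dimensional. The Riesz projection $P$ for its spectrum in the upper half plane has finite rank, and for some $N<\infty$
\[ e^{-itL}=e^{-itL}P+O(t^N),\qquad t\to+\infty, \]
in the operator norm of $\cH$.}

\medskip

\textbf{Corollary.} {\it Let the wave number $k$ range over $(0,\infty)$. The set of $k$ for which the flow has an unstable mode is a finite union of bounded open intervals. The number of distinct unstable eigenvalues is bounded uniformly in $k$.}

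\medskip

The second main result concerns the decay of the velocity, known as inviscid damping. For monotone flows without eigenvalues, Wei, Zhang and Zhao \cite{WZZ1} proved Orr's rates, $t^{-1}$ for $u$ and $t^{-2}$ for its vertical component. Bouchet and Morita \cite{BM} found that these rates survive a nondegenerate critical point, because the vorticity is depleted there. Proofs are given in \cite{WZZ2,WZZ3,IIJ,BG1,BCJ}. These papers require the critical points to be nondegenerate, and they either impose spectral hypotheses or deal with a particular flow. Bian and Grenier \cite{BG2} constructed and estimated local solutions of the Rayleigh equation near critical points of any order, and they remark in \cite{BG1} that their technique could handle such points. We know of no damping theorem for general flows of this kind, and of no determination of the rate.

By the \emph{order} of a point $y_0\in I$ we mean the multiplicity of the zero of $U-U(y_0)$ at $y_0$. A critical point is called \emph{exceptional} if its order is at least $3$ or it is an end of $I$. Put
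\[
\gamma=\begin{cases} 1, & \text{if there are no exceptional points},\\[2pt] \dfrac{3}{2m}, & \text{if $m$ is the highest order of an exceptional point}.\end{cases}
\]
The next two assertions are contained in Theorem \ref{th2}.

\medskip

\textbf{Theorem.} {\it There are an integer $n$ and a closed subspace of finite codimension in $\cH^n$ on which
\[ \|u(t)\|_{L^2}\le C(1+t)^{-\gamma}\|\omega_0\|_{H^n},\qquad t\ge0 . \]
If $\gamma<1$, the rate cannot be improved on any subspace of finite codimension. In fact, $\limsup_{t\to+\infty}t^\gamma\|u(t)\|_{L^2}>0$ whenever $\omega_0\in\cH^n$ and $\omega_0(\cdot,y_0)\not\equiv0$ for some exceptional point $y_0$ of order $m$.}

\medskip

\textbf{Proposition.} {\it For each single harmonic $\omega_0=e^{ikx}f(y)$, both of Orr's rates hold and $e^{iktU}\omega(t)$ converges in $L^2$, provided that $f$ is sufficiently smooth and satisfies finitely many linear conditions.}

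\medskip

Thus an exceptional point lowers the damping rate, while the spectral obstructions to damping affect only finitely many degrees of freedom. Some conditions on the data are unavoidable, since the flow may be unstable. Real eigenvalues can produce growth too, see \cite{LRWZ}. Our proofs give no values for $N$, $n$ or the codimension. Under their additional hypotheses, the papers cited above need less smoothness and give finer information, such as pointwise bounds.

The main idea comes from Romanov's paper \cite{Rom} on the linear Boltzmann equation in a slab. There the spectral problem near a logarithmic branch point is reduced to a determinant which is a \emph{convergent} series in powers of $z$ and $\ln z$. Such a series, unless it is zero, is bounded below by a power of $|z|$. This excludes accumulation of eigenvalues and gives a power bound for the evolution. (A general theory of such series was later developed in \cite{MS}.) In the transport problem the expansion is read off an explicit kernel. No explicit kernel is available here, since at a critical value several poles of the Rayleigh equation merge. We obtain the expansion from a convergent normal form, of the classical Poincar\'e--Dulac type, in two variables.

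The real variable estimates use several devices from earlier work on damping. Limiting absorption by rescaling and compactness appears in \cite{WZZ2}. Weights adapted to a nondegenerate critical point, the favourable sign of the inverse square potential, and the subtraction of $\omega_0/U''$ appear in \cite{IIJ}, see also \cite{BCJ}. Differentiation along the critical layer and related commutator arguments appear in \cite{WZZ1,GNRS,WZZhu}.

Section 2 contains the expansion of the determinant. In Section 3 we estimate the resolvent, uniformly for large wave numbers, and prove Theorem \ref{th1} and the Corollary. Damping is treated in Section 4.

\subsection{Notation and Preliminaries}

$\|\cdot\|$ is the norm of $L^2(I)$, and $\C_+$ is the open upper half plane. We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ for $a\lesssim b\lesssim a$.

For $k>0$ let $G_k=(k^2-\partial_y^2)^{-1}$, with the Dirichlet condition if $I$ is a segment, and let
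\[ L_k=U+U''G_k . \]
On the harmonic $e^{ikx}$ the operator $L$ acts as $kL_{|k|}$. Equation \eqref{euler} is real, so it is enough to consider $k>0$. We use the time variable $\tau=kt$.

The operator $L_k-U$ is compact. Hence the spectrum of $L_k$ off $U(I)$ consists of isolated eigenvalues of finite algebraic multiplicity. For $c\in\C_+$ put
\[ T=T(c)=-\partial_y^2+k^2+q,\qquad q=\frac{U''}{U-c}, \]
with the same boundary condition. Then $L_k-c=(U-c)TG_k$, and at regular points
\begin{equation}\label{res}
(L_k-c)^{-1}F=\frac{F-U''\vp}{U-c},\qquad G_k(L_k-c)^{-1}F=\vp,\qquad\text{where}\quad \vp=T^{-1}\frac F{U-c}.
\end{equation}

Let $\mathcal M$ be the transfer matrix of the equation $T\vp=0$. It carries $(\vp,\vp')$ from the left end of the segment to the right one, or once around the circle. Put $W(c,k)=\mathcal M_{12}$ in the first case and $W(c,k)=\det(1-\mathcal M)$ in the second; the latter does not depend on the base point. The function $W(\cdot,k)$ is holomorphic in $\C_+$, and its zeros are the eigenvalues of $L_k$ there. Since $L_k$ is bounded, $W(\cdot,k)\not\equiv0$.

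Finally, let $R=2+2\max|U|+2\max|U''|$, so that $\|L_k\|<R/2$ for $k\ge1$, and
\[ \cD=\{c:\ |\Re c|\le2R,\ 0<\Im c\le R\}. \]

\section{Characteristic Determinant near the Real Axis}

\begin{lemma}\label{normal}
Let $A(\eta,\xi)$ be a $2\times2$ matrix holomorphic near the origin of $\C^2$, with $A(0,0)=\Lambda=\operatorname{diag}(\lambda_1,\lambda_2)$, where $\lambda_1>\lambda_2$ are integers. Then there are matrices $\Gamma(\eta,\xi)$ and $K(s)$, holomorphic near the origin, such that $\Gamma(0,0)=1$, $K(0)$ is strictly upper triangular, and
\[ Y(\eta)=\Gamma(\eta,s/\eta)\,\eta^\Lambda|\eta|^{K(s)} \]
is a fundamental matrix of the system $\eta Y'=A(\eta,s/\eta)Y$ for real $\eta$ with $|\eta|$ and $|s/\eta|$ small. If $A$ depends holomorphically on a parameter and $\Lambda$ is fixed, then locally so do $\Gamma$ and $K$.
\end{lemma}

\begin{proof}
Consider the Banach algebra of matrix series $\sum_{a+b>0}Z_{ab}\eta^a\xi^b$ with the norm $\sum|Z_{ab}|\delta_0^{a+b}$. For small $\delta_0$ the norm of $A_1=A-\Lambda$ is at most $1/10$. Let $\vartheta=\eta\partial_\eta-\xi\partial_\xi$, and let $E_{ij}$ be the matrix units. The map $S\mapsto\vartheta S-[\Lambda,S]$ multiplies the monomial $\eta^a\xi^bE_{ij}$ by the integer $a-b-\lambda_i+\lambda_j$. Let $\Pi$ be the projection on the monomials for which this integer is zero. Let $\Theta$ annihilate these monomials and divide each of the others by its integer. Taking the sum of the moduli of the entries as the matrix norm, we have $\|\Pi\|,\|\Theta\|\le1$. Therefore
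\[ Z\mapsto A_1+A_1\Theta Z-(\Theta Z)(\Pi Z) \]
is a contraction of the ball of radius $1/5$. Its fixed point $Z$ is holomorphic in the parameter, being a uniform limit of iterations.

Put $\Gamma=1+\Theta Z$ and $B=\Pi Z$. The matrix $\Gamma$ is invertible for $|\eta|,|\xi|<\delta_0$, and the fixed point equation reads
\[ \vartheta\Gamma=A\Gamma-\Gamma(\Lambda+B). \]
On the curve $\eta\xi=s$ the operator $\vartheta$ acts as $\eta\,\mathrm d/\mathrm d\eta$, and each monomial of $B_{ij}$ has the form $\eta^{\lambda_i-\lambda_j}s^b$. Thus $B=\eta^\Lambda K(s)\eta^{-\Lambda}$ with $K$ holomorphic for $|s|<\delta_0^2$. A monomial with $b=0$ has $\lambda_i-\lambda_j=a>0$, so $K(0)$ is strictly upper triangular. It remains to note that $\eta^\Lambda|\eta|^{K(s)}$ solves the system with the matrix $\Lambda+B$.
\end{proof}

\begin{proposition}\label{expansion}
For any real $c_0$ and $k_1$ there are integers $M\ge1$, $p$, and a function $\Psi$ holomorphic near $(0,0,k_1)\in\C^3$, such that
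\begin{equation}\label{Wexp}
W(c,k)=s^{-p}\,\Psi(s,s\ln s,k),\qquad s=\bigl(-i(c-c_0)\bigr)^{1/M},
\end{equation}
for all $(c,k)\in\C_+\times\R$ close to $(c_0,k_1)$. The branches are the principal ones.
\end{proposition}

\begin{proof}
Both sides of \eqref{Wexp} are holomorphic in $c$ in a half disc, so it suffices to consider $c=c_0+i\eps$ with small $\eps>0$. Let $\cR$ be the set of functions of $(\eps,k)$ which have the form \eqref{Wexp} for some $M$, $p$, $\Psi$. If $s=s_1^l$ then $s\ln s=ls_1^{l-1}\cdot s_1\ln s_1$. Hence $M$ may be replaced by any of its multiples, and $\cR$ is an algebra. We shall cut $I$ into finitely many pieces whose transfer matrices have entries in $\cR$.

Outside the $\delta$-neighbourhoods of the zeros of $U-c_0$ the transfer matrices are holomorphic in $(\eps,k)$. Let $y_0$ be such a zero, $m\ge1$ its order, $\eta=y-y_0$ and $s=\eps^{1/m}$. Then
\[ U-c=\eta^mU_1(\eta)-is^m, \]
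where $U_1$ is analytic and $U_1(0)$ is real and nonzero.

On the piece $|\eta|\le s/\delta$ put $\eta=sz$. The equation becomes
\[ \frac{\mathrm d^2\vp}{\mathrm dz^2}=\Bigl(s^2k^2+\frac{s^{2-m}U''(y_0+sz)}{z^mU_1(sz)-i}\Bigr)\vp,\qquad |z|\le1/\delta . \]
Since $z^mU_1(0)$ is real, the coefficient is holomorphic in $s$ in a full neighbourhood of $0$, uniformly in $z$. So is the transfer matrix. Returning to the variable $y$ introduces only factors $s^{\pm1}$.

On the pieces $s/\delta\le\pm\eta\le\delta$ the vector $(\vp,\eta\vp')$ satisfies $\eta Y'=A(\eta,s/\eta)Y$, where
\[ A(\eta,\xi)=\begin{pmatrix}0&1\\ k^2\eta^2+\dfrac{\eta^{2-m}U''(y_0+\eta)}{U_1(\eta)-i\xi^m}&1\end{pmatrix}. \]
This matrix is holomorphic near the origin. Its lower left entry equals $m(m-1)$ there, so the eigenvalues of $A(0,0)$ are $m$ and $1-m$. After a constant change of basis Lemma \ref{normal} applies. If $\delta$ is small, the transfer matrix from $\pm s/\delta$ to $\pm\delta$ is
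\[ \Gamma(\pm\delta,\pm s/\delta)\,(\pm\delta)^\Lambda\,\delta^{2K(s)}\,s^{-K(s)}\,(\pm s/\delta)^{-\Lambda}\,\Gamma(\pm s/\delta,\pm\delta)^{-1}. \]
All factors except $s^{-K(s)}$ are holomorphic in $(s,k)$ up to a power of $s$. Let $s_1=\sqrt s$ and $E=\operatorname{diag}(s_1,1)$. As $K(0)$ is strictly upper triangular, $EK(s)E^{-1}=s_1K_1(s_1)$ with a holomorphic $K_1$. Consequently the entries of
\[ s^{-K(s)}=E^{-1}\exp\bigl(-2s_1\ln s_1\,K_1(s_1)\bigr)E \]
belong to $\cR$.
\end{proof}

\begin{corollary}\label{lower}
For each $k>0$ there are a finite set $\Sigma\subset\overline{\cD}$ and a number $N$ such that $|W(c,k)|\gtrsim\operatorname{dist}(c,\Sigma)^N$ for $c\in\cD$.
\end{corollary}

\begin{proof}
Fix a real $c_0$. The function $\Psi(\cdot,\cdot,k)$ is not identically zero. Let $\Psi_n$, of degree $n$, be its lowest nonzero homogeneous part. Then
\[ W=s^{n-p}\Bigl(\Psi_n(1,\ln s)+O\bigl(|s|\,|\ln s|^{n+1}\bigr)\Bigr). \]
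Since $\Psi_n(1,\cdot)$ is a nonzero polynomial, $|W|\gtrsim|s|^{n-p}$ in a half disc centred at $c_0$. Finitely many such discs cover $[-2R,2R]$. The remaining part of $\cD$ is compact in $\C_+$, so it contains finitely many zeros of $W$, each of finite order. Let $\Sigma$ consist of these zeros and the centres.
\end{proof}

\section{Rayleigh Operator: Spectrum and Remainder}

Unless stated otherwise, the constants below are independent of $c\in\cD$ and of $k$.

Let $\{y_j\}$ be the finite set consisting of the critical points of $U$ and the ends of $I$. Let $m_j\ge1$ be the order of $y_j$, $c_j=U(y_j)$, and let $I_j$ be the closed arc of points for which $y_j$ is a nearest point of this set. On $I_j$ we write $r=|y-y_j|$. Fix a smooth function $h\ge0$ which vanishes exactly at the points $y_j$ and has $h''(y_j)>0$. Define
\begin{gather*}
d=d(c)=\min_j|c-c_j|,\qquad \sigma_j=|c-c_j|^{1/m_j},\\
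\rho=\min_j\bigl(|y-y_j|+\sigma_j\bigr),\qquad \mu=\bigl(hU'^2+|U-c|^2\bigr)^{1/2}.
\end{gather*}
On $I_j$ we have $hU'^2\asymp r^{2m_j}$ and $|U-c_j|\lesssim r^{m_j}$, whence
\begin{equation}\label{scales}
\rho\asymp r+\sigma_j,\qquad \mu\asymp\rho^{m_j},\qquad d\lesssim\mu\lesssim\rho\lesssim1 .
\end{equation}
From now on we include the points $c_j$ in the set $\Sigma$ of Corollary \ref{lower}.

By a weight we mean a function $w=\rho^a\mu^b$. Let $\partial_c$ denote differentiation in $\Re c$. Let $S(w)$ be the class of functions $g(y,c)$ such that $|\partial_y^n\partial_c^lg|\lesssim w\rho^{-n}\mu^{-l}$ for all $n,l$. By \eqref{scales}, $U-c\in S(\mu)$ and $h\in S(\rho^2)$. It follows that $U''\in S(\mu/\rho^2)$ and $\mu^\beta\in S(\mu^\beta)$ for real $\beta$. Moreover,
\begin{equation}\label{bezout}
v:=\frac{hU'}{\mu^2}\in S\Bigl(\frac\rho\mu\Bigr),\qquad \theta:=\frac{U-\bar c}{\mu^2}\in S\Bigl(\frac1\mu\Bigr),\qquad vU'+\theta(U-c)=1 .
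\end{equation}
Note that $v$ vanishes at the ends of $I$. With $\ell=\ln((U-c)/\mu)$, the principal branch, \eqref{bezout} gives
\begin{equation}\label{logid}
\frac1{U-c}=\theta+\frac{v\mu'}\mu+v\ell' .
\end{equation}

Put $\|g\|_{[w]}=\|wg'\|+\|wg/\rho\|$. Let $X$ be the space $H^1_0(I)$, or $H^1(I)$ for the circle, with the norm $\|\cdot\|_X=\|\cdot\|_{[1]}$. Let $\|\cdot\|_*$ be the dual norm with respect to the pairing $\int fg\dd y$. Then $\|g\|_*\lesssim\|g\|$ and $\|\vp\|_{H^1}\lesssim\|\vp\|_X$.

\begin{lemma}\label{weights}
Let $\ell_1=1+|\ell|$. For any weight $w$,
\begin{gather}
\|\ell_1^2\,wg/\rho\|\lesssim\|g\|_{[w]},\qquad \int_I\frac{\ell_1^2}\rho\dd y\lesssim\ln(2+1/d),\label{w1}\\
\Bigl|\int_I\frac{g\dd y}{U-c}\Bigr|\lesssim\int_I\frac{\ell_1}\mu\bigl(|g|+\rho|g'|\bigr)\dd y,\qquad \Bigl\|\frac g{U-c}\Bigr\|_*\lesssim\|g\|_{[\rho^2/\mu]}.\label{w2}
\end{gather}
\end{lemma}

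\begin{proof}
Cut each $I_j$ dyadically in $r+\sigma_j$. This gives $O(\ln(2+1/d))$ intervals $J$, on each of which $\rho\asymp|J|$ and $\mu$ is constant up to bounded factors. At points where $|U-c|\le\alpha\mu$ with $\alpha\le1/2$ we have $hU'^2\ge3\mu^2/4$, and so $|U'|\gtrsim\mu/\rho$. Since $U$ takes each value at most twice on $I_j$, the set of these points in $J$ has measure $O(\alpha|J|)$. Therefore $\int_J\ell_1^4\lesssim|J|$. Together with the inequality $\sup_J|g|^2\lesssim|J|^{-1}\int_J|g|^2+|J|\int_J|g'|^2$, this yields \eqref{w1}.

The first bound in \eqref{w2} follows from \eqref{logid} on integrating by parts. For the second one, apply the first to $g\vp$ with $\vp\in X$, and use \eqref{w1} for $\vp$ and for $g$.
\end{proof}

The following lemma says that the flows obtained by magnifying $U$ at a point have neither unstable nor neutral modes.

\begin{lemma}\label{liouville}
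Let $V(z)=\alpha z^m$ with real $\alpha\ne0$, and let $\kappa\ge0$, $\zeta\neq0$, $\Im\zeta\ge0$. Suppose that
\[ -\Phi''+\kappa^2\Phi+\frac{V''}{V-\zeta-i0}\,\Phi=0,\qquad \Phi',\ \frac\Phi{1+|z|},\ \kappa\Phi\in L^2, \]
either on $\R$ with $m\ge2$, or on a half line $\pm z>0$ with $m\ge1$ and $\Phi(0)=0$. Then $\Phi=0$.
\end{lemma}

\begin{proof}
The potential is $O(z^{-2})$ at infinity. Testing the equation with $\bar\Phi$ times a dilated cutoff, we get
\begin{equation}\label{form}
\int|\Phi'|^2+\kappa^2|\Phi|^2+\frac{V''|\Phi|^2}{V-\zeta-i0}\dd z=0 .
\end{equation}
This settles the case $m=1$. Let $m\ge2$. If $\Im\zeta>0$, multiply \eqref{form} by $\zeta$ and take the imaginary part, as in Fj{\o}rtoft's criterion:
\[ \int|\Phi'|^2+\kappa^2|\Phi|^2+\frac{VV''|\Phi|^2}{|V-\zeta|^2}\dd z=0 . \]
Since $VV''>0$ for $z\ne0$, we get $\Phi=0$.

Let $\zeta$ be real. If $V-\zeta$ has no zeros, then $V\zeta\le0$ and the potential is positive for $z\ne0$, so \eqref{form} gives $\Phi=0$. Otherwise let $z_i$ be the zeros, which are simple. The imaginary part of \eqref{form} is $\pi\sum V''(z_i)|\Phi(z_i)|^2/|V'(z_i)|$, and every $V''(z_i)$ has the sign of $\zeta$. Hence $\Phi(z_i)=0$, and $\Phi\in H^2_{\rm loc}$ by Hardy's inequality. On the ray $z/z_1>1$ the potential is positive. Testing the equation on this ray shows that $\Phi=0$ there. Near any $z_i$ we have $|\Phi''|\le C|\Phi|/|z-z_i|$. So if $\Phi'(z_i)=0$, the maximum of $|\Phi'|$ over $|z-z_i|\le\delta$ is at most $C\delta$ times itself, and $\Phi=0$ near $z_i$. By uniqueness for the Cauchy problem off the points $z_i$, $\Phi=0$ everywhere.
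\end{proof}

\begin{proposition}\label{apriori}
For all $k\ge0$, $c\in\cD$ and $\vp\in X$,
\[ \|\vp\|_X+k\|\vp\|\lesssim\|T\vp\|_*+\|\vp\| . \]
\end{proposition}

\begin{proof}
The function $r^2q$ tends to $m_j(m_j-1)$ when $r\to0$ and $\sigma_j/r\to0$. Fix a large $M$ and a small $\delta$ so that
\[ r^2\,\Re q\ge m_j(m_j-1)-1/8\qquad\text{for } M\sigma_j\le r\le\delta . \]
Let $E$ be the union over $j$ of the sets $\{y\in I_j:\ r\le2M\sigma_j\text{ or }r\ge\delta/2\}$. Choose $\chi$ supported in $E$, with $0\le\chi\le1$ and $|\chi'|\lesssim1/\rho$, which equals $1$ where $r\le M\sigma_j$ or $r\ge\delta$. If $m_j=1$, then $y_j$ is an end of $I$ and $\int_{I_j}|\vp|^2r^{-2}\le4\int_{I_j}|\vp'|^2$. Hence in all cases
\[ \int_I|\vp'|^2+(1-\chi)\Re q\,|\vp|^2\dd y\gtrsim\|\vp'\|^2+\|\vp/\rho\|^2_{L^2(I\setminus E)} . \]
By \eqref{w2}, the Schwarz inequality and \eqref{w1},
\[ \Bigl|\int_I\chi q|\vp|^2\dd y\Bigr|\lesssim\|\ell_1\vp/\rho\|_{L^2(E)}\|\vp\|_X\lesssim\|\vp/\rho\|_{L^2(E)}^{1/2}\|\vp\|_X^{3/2}. \]
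Taking the real part of $\int\bar\vp\,T\vp$, we obtain
\begin{equation}\label{garding}
\|\vp\|_X^2+k^2\|\vp\|^2\lesssim\|T\vp\|_*^2+\|\vp\|^2+\sum_j\sigma_j^{-2}\int_{|y-y_j|\le2M\sigma_j}|\vp|^2\dd y .
\end{equation}

Suppose the proposition is false. Then there is a sequence of triples $(\vp,c,k)$ along which $\|\vp\|_X+k\|\vp\|=1$ and $\|T\vp\|_*+\|\vp\|\to0$. Along a subsequence, one term of the sum in \eqref{garding} stays above a positive constant. For this $j$ it follows that $\sigma=\sigma_j\to0$ and that $k\sigma$ is bounded. We may assume that $k\sigma\to\kappa$ and $\zeta_\sigma:=(c-c_j)\sigma^{-m_j}\to\zeta$, where $|\zeta|=1$. Put
\[ \Phi_\sigma(z)=\sigma^{-1/2}\vp(y_j+\sigma z),\qquad V_\sigma(z)=\sigma^{-m_j}\bigl(U(y_j+\sigma z)-c_j\bigr). \]
Then $V_\sigma\to V=\alpha z^{m_j}$ locally with all derivatives. The functions $\Phi_\sigma'$, $\Phi_\sigma/(1+|z|)$ and $k\sigma\Phi_\sigma$ are bounded in $L^2$ on the rescaled arc $I_j$. A subsequence of $\Phi_\sigma$ converges to some $\Phi$, locally uniformly and weakly in $H^1_{\rm loc}$. By the choice of $j$, $\Phi\ne0$.

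Now pair $T\vp$ with $\sigma^{1/2}g((y-y_j)/\sigma)$, where $g$ is a test function. These functions are bounded in $X$, so
\[ \int\Phi_\sigma'g'+k^2\sigma^2\Phi_\sigma g+\frac{V_\sigma''\Phi_\sigma g}{V_\sigma-\zeta_\sigma}\dd z\to0 . \]
Near a real zero of $V-\zeta$ write $(V_\sigma-\zeta_\sigma)^{-1}=(\ln(V_\sigma-\zeta_\sigma))'/V_\sigma'$ and integrate by parts. The logarithms converge in $L^2_{\rm loc}$, so one can pass to the limit. Thus $\Phi$ satisfies the hypotheses of Lemma \ref{liouville}, a contradiction.
\end{proof}

The operator $T\colon X\to X^*$ is Fredholm of index zero. Let $\cN(c)$ be the norm of its inverse. By Proposition \ref{apriori} there is a $k_0\ge1$ such that
\begin{equation}\label{high}
\|\vp\|_X+k\|\vp\|\lesssim\|T\vp\|_*,\qquad k\ge k_0,\ c\in\cD .
\end{equation}
In particular $\cN(c)\lesssim1$ for $k\ge k_0$. For the remaining $k$ we use Section 2.

\begin{proposition}\label{power}
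For each fixed $k>0$ there are $C$ and $N$ such that $\cN(c)\le C\operatorname{dist}(c,\Sigma)^{-N}$ for $c\in\cD\setminus\Sigma$.
\end{proposition}

\begin{proof}
By \eqref{logid}, $q=a+b'$, where $b=U''v\ell$, $|b|\lesssim\ell_1/\rho$ and $|a|\lesssim\ell_1/\rho^2$. If $T\vp=g\in L^2$, the vector $Y=(\vp,\rho(\vp'-b\vp))$ satisfies
\[ Y'=\begin{pmatrix}b&1/\rho\\ \rho(k^2+a-b^2)&\rho'/\rho-b\end{pmatrix}Y-\begin{pmatrix}0\\ \rho g\end{pmatrix}. \]
The matrix is $O(\ell_1^2/\rho)$. By \eqref{w1} and Gronwall's inequality, all transfer matrices of this system are $O(d^{-C})$. For a segment, the upper right entry of the transfer matrix across $I$ equals $W$ divided by the value of $\rho$ at the left end. For a circle, the monodromy matrix is similar to $\mathcal M$. We determine the initial value of $Y$ from the boundary condition by Cramer's rule and find
\[ \|T^{-1}\|_{L^2\to L^2}\lesssim d^{-C}\bigl(1+|W|^{-1}\bigr) \]
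with another $C$.

By Proposition \ref{apriori} the same bound holds for $\|T^{-1}\|_{L^2\to X}$. This norm equals $\|T^{-1}\|_{X^*\to L^2}$, because $T$ is symmetric with respect to the bilinear pairing. A second application of Proposition \ref{apriori} gives the bound for $\cN(c)$. It remains to use Corollary \ref{lower} and the inequality $d\ge\operatorname{dist}(c,\Sigma)$.
\end{proof}

\begin{theorem}\label{th1}
For $k\ge k_0$ the operator $L_k$ has no eigenvalues, and $\|e^{-i\tau L_k}\|\lesssim1+\tau/k$ for $\tau\ge0$. For each $k\ge1$ it has finitely many eigenvalues, their root subspaces are finite dimensional, and
\[ \|e^{-i\tau L_k}(1-P_k)\|\le C_k(1+\tau)^{N_k},\qquad\tau\ge0, \]
where $P_k$ is the Riesz projection for the spectrum in $\C_+$.
\end{theorem}

\begin{proof}
The eigenvalues in $\C_+$ lie in $\Sigma$, and by \eqref{high} there are none if $k\ge k_0$. Those in the lower half plane are their conjugates. Let $L_k\omega=c\,\omega$ with real $c$, and let $\vp=G_k\omega$. By dominated convergence,
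\[ T(c+i\eps)\vp=-\frac{i\eps\,\omega}{U-c-i\eps}\to0\quad\text{in }L^2\text{ as }\eps\downarrow0 . \]
Hence $\omega=0$ if $k\ge k_0$ or $c\notin\Sigma$. Off the finitely many zeros of $U-c$ the function $\vp$ solves a regular second order equation, so each eigenspace is finite dimensional.

By \eqref{res}, Proposition \ref{power} and complex conjugation,
\[ \|(L_k-c)^{-1}\|\le C_k|\Im c|^{-N-2} \]
for small $\Im c\ne0$. This bounds the length of Jordan chains at real points, so the root subspaces are finite dimensional. For large $\tau$, integrate $e^{-ic\tau}(L_k-c)^{-1}$ over the boundary of the rectangle $|\Re c|\le R$, $|\Im c|\le1/\tau$. The result is $O(\tau^{N+2})$. The eigenvalues in the lower half plane contribute decaying terms. This proves the last assertion.

Let $k\ge k_0$, $\psi(\tau)=G_ke^{-i\tau L_k}f$, and let $\vp(c)$ be given by \eqref{res} with $F=f$. The spectrum of $L_k$ is real, so
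\begin{equation}\label{laplace}
\vp(c)=i\int_0^\infty e^{ic\tau}\psi(\tau)\dd\tau,\qquad c\in\C_+ .
\end{equation}
For $0<\Im c\le1$ we have $k\|\vp(c)\|\lesssim\|f/(U-c)\|$. In $\cD$ this follows from \eqref{high}, and for $|\Re c|>2R$ from the Neumann series. Parseval's identity on the line $\Im c=\eps$ gives
\[ k^2\int_0^\infty e^{-2\eps\tau}\|\psi(\tau)\|^2\dd\tau\lesssim\eps^{-1}\|f\|^2 . \]
Taking $\eps=1/\tau$, we get $\int_0^\tau\|\psi\|\lesssim\tau\|f\|/k$ for $\tau\ge1$. The function $\omega=e^{-i\tau L_k}f$ satisfies
\begin{equation}\label{duhamel}
\partial_\tau\bigl(e^{i\tau U}\omega\bigr)=-ie^{i\tau U}U''\psi ,
\end{equation}
and so $\|\omega(\tau)\|\lesssim(1+\tau/k)\|f\|$. For $\tau\le1$ this bound is trivial.
\end{proof}

Since $\tau/k=t$ and only finitely many harmonics have $|k|<k_0$, the first Theorem of the Introduction follows.

To derive the Corollary we use the o-minimality of the real field with the exponential function and the restricted analytic functions \cite{DM}. It means that a definable subset of $\R$ is a finite union of points and intervals. It implies that the cardinalities in a definable family of finite sets are bounded \cite[Chapter 3]{Dr}. Consider
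\[ \mathcal Z=\{(c,k)\in\C_+\times(0,\infty):\ W(c,k)=0\}. \]
On this set $k<k_0$, and $|c|\le\max|U|$ by Howard's argument \cite{How}. Indeed, if $T\vp=0$ and $g=\vp/(U-c)$, then $\int(U-c)^2Q=0$ with $Q=|g'|^2+k^2|g|^2$, whence $|c|^2\int Q=\int U^2Q$. Thus the closure of $\mathcal Z$ is compact. It is covered by finitely many boxes in each of which $W$ is either a restricted analytic function or is given by \eqref{Wexp} with a restricted analytic $\Psi$. The principal branch of the logarithm is definable, and hence so is $\mathcal Z$. Its fibres over $k$ are finite by Corollary \ref{lower}, and its projection on the $k$ axis is open by Hurwitz's theorem. The Corollary follows.

\section{Inviscid Damping}

In this section $k\ge1$, $\tau\ge1$ and $\psi(\tau)=G_ke^{-i\tau L_k}f$. For $\tau\le1$ all the decay estimates are trivial. We work on a line $c=\xi+i\eps$, $0<\eps\le1/\tau$, which contains no eigenvalues of $L_k$.

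Suppose that $(L_k-c)^{-1}f$ is holomorphic in $\C_+$ and that
\begin{equation}\label{split}
f=F(c)+(L_k-c)Q(c),
\end{equation}
where $F$ and $Q$ are polynomials in $c$ with coefficients in $L^2(I)$. Define $\vp$ by \eqref{res}, and for $\chi\in C_0^\infty(-2R,2R)$ put
\[ J_\chi=\int e^{-ic\tau}\chi(\xi)\vp(c)\dd\xi . \]
Fix such a function $\chi_0$ equal to $1$ on $[-R,R]$. By the Laplace inversion formula, $2\pi i\,\psi(\tau)=\int e^{-ic\tau}G_k(L_k-c)^{-1}f\dd\xi$. We split this integral by means of $\chi_0$, and integrate by parts twice in the term containing $1-\chi_0$ and in the term containing $\chi_0G_kQ$. This gives
\begin{equation}\label{repr}
\|2\pi i\,\psi(\tau)-J_{\chi_0}\|_{H^1}\lesssim\tau^{-2}\bigl(\|f\|+\|Q\|\bigr).
\end{equation}
Here $\|Q\|$ is the sum of the norms of the coefficients, and the constant depends on the degree of $Q$.

To estimate $J_\chi$ we use the vector field
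\[ D=\partial_c+v\partial_y . \]
It preserves the boundary condition and maps $S(w)$ into $S(w/\mu)$. By \eqref{bezout}, $D(U-c)=-\theta(U-c)$, so that $D\frac g{U-c}=\frac{(D+\theta)g}{U-c}$.

\begin{lemma}\label{deriv}
Let $n\le2$, and let the coefficients of $F$ belong to $C^{n+1}(I)$. Then
\[ \|D^n\vp\|_X\lesssim\cN(c)\Bigl(\|(D+\theta)^nF\|_{[\rho^2/\mu]}+\sum_{l<n}\|D^l\vp\|_{[\mu^{l-n}]}\Bigr). \]
\end{lemma}

\begin{proof}
Let $\cO_n$ be the class of operators $\partial_ya_2\partial_y+a_1\partial_y+a_0/(U-c)$ with $a_2\in S(\mu^{-n})$, $a_1\in S(\mu^{-n}/\rho)$ and $a_0\in S(\mu^{1-n}/\rho^2)$. By \eqref{w2}, such an operator is bounded from the norm $\|\cdot\|_{[\mu^{-n}]}$ to the norm $\|\cdot\|_*$. We have
\[ [D,\partial_ya\partial_y]=\partial_y(Da-2av')\partial_y+av''\partial_y,\qquad [D,a\partial_y]=(Da-av')\partial_y, \]
and therefore $[D,\cO_n]\subset\cO_{n+1}$. Since $T-k^2\in\cO_0$, the assertion follows from \eqref{w2} and the identities
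\begin{align*}
TD\vp&=\frac{(D+\theta)F}{U-c}-[D,T]\vp,\\
TD^2\vp&=\frac{(D+\theta)^2F}{U-c}-2[D,T]D\vp-[D,[D,T]]\vp .\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{integrals}
Let $\chi$ be supported in an interval of length $\lambda$, let $1<p\le2$, and put
\[ A=\|\vp\|_X+\Bigl\|\frac{\rho F}\mu\Bigr\|,\qquad B=\|D\vp\|_X+\|\vp\|_{[1/\mu]}+\Bigl\|\frac{\rho F}{\mu^2}\Bigr\|+\Bigl\|\frac{\rho\,\partial_cF}\mu\Bigr\| . \]
Then
\begin{equation}\label{int1}
\tau\|J_\chi\|_{H^1}\le C_p\,k^2\lambda^{1-1/p}\,\bigl\|\,|\chi'|A+|\chi|B\,\bigr\|_{L^p(\mathrm d\xi)} .
\end{equation}
Moreover,
\begin{equation}\label{int2}
\tau\|J_{\chi_0}\|_{H^1}+\tau^2\|J_{\chi_0}\|\lesssim k^2\sup_{|\xi|\le2R}d^{-3}\Bigl(\sum_{n\le2}\|D^n\vp\|_X+\|F\|+\|\partial_cF\|\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $g(y,\xi)$ vanish for $\xi$ outside an interval of length $\lambda$. For fixed $y$, the $L^1$ norm of its Fourier transform in $\xi$ is at most $C_p\lambda^{1-1/p}\|\partial_\xi g\|_{L^p}$. For frequencies above $1/\lambda$ this follows from the H\"older and Hausdorff--Young inequalities, and for lower ones from $\sup|g|\le\lambda^{1-1/p}\|\partial_\xi g\|_{L^p}$. Since $(U-c)^{-1}=i\int_0^\infty e^{-i(U-c)s}\dd s$ and $\eps\tau\le1$, Minkowski's inequality gives
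\begin{equation}\label{singular}
\Bigl\|\int\frac{e^{-ic\tau}g}{U-c}\dd\xi\Bigr\|\le C_p\,\lambda^{1-1/p}\Bigl(\int\|\partial_\xi g\|^p\dd\xi\Bigr)^{1/p}.
\end{equation}

Integration by parts yields
\[ i\tau J_\chi=\int e^{-ic\tau}\bigl(\chi'\vp+\chi D\vp-\chi v\vp'\bigr)\dd\xi . \]
The equation for $\vp$ shows that
\begin{equation}\label{vphi}
(v\vp')'=v'\vp'+k^2v\vp+\frac g{U-c},\qquad g=v(U''\vp-F).
\end{equation}
We have $\|\vp\|_{H^1}\lesssim A$, and $\|D\vp\|_{H^1}$, $\|v\vp'\|$, $\|v'\vp'\|$, $\|v\vp\|$ are $O(B)$. The corresponding terms are estimated by H\"older's inequality. Next, $vU''\in S(1/\rho)$ and $\partial_c\vp=D\vp-v\vp'$, so $\|g\|\lesssim A$ and $\|\partial_cg\|\lesssim B$. Applying \eqref{singular} to $\chi g$, we obtain \eqref{int1}. The bound for the first term of \eqref{int2} follows, as $\mu\gtrsim d$.

For the second term, integrate by parts twice and use the identity
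\[ \partial_c^2\vp=D^2\vp-2v(D\vp)'-(\partial_cv)\vp'+v(v\vp')' \]
together with \eqref{vphi}. Every term except $\chi_0vg/(U-c)$ is bounded in $L^2(I)$ by the right hand side of \eqref{int2}. To that term we apply \eqref{singular}, noting that $\|vg\|+\|\partial_c(vg)\|\lesssim d^{-2}A+d^{-1}B$.
\end{proof}

The singularities allowed by Proposition \ref{power} will be cancelled by a polynomial in $L_k$. The next lemma shows that this costs only finitely many conditions.

\begin{lemma}\label{division}
Fix $k$, an integer $n\ge0$ and a polynomial $\mathsf p\ne0$. There are an integer $n'$, a closed subspace $\mathcal F\subset C^{n'}(I)$ of finite codimension, and a bounded linear map $f\mapsto g$ from $\mathcal F$ to $C^n(I)$, such that $\mathsf p(L_k)g=f$.
\end{lemma}

\begin{proof}
By composition it is enough to consider $\mathsf p(c)=c-z$. If $z\notin U(I)$, then $L_k-z$ is a Fredholm operator in $C^n(I)$, and we take its range for $\mathcal F$.

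Let $z\in U(I)$ and $q=U''/(U-z)$. Near a zero $y_0$ of $U-z$ we have $|k^2+q|\le C_0\eta^{-2}$, where $\eta=y-y_0$. Take $l>n$ with $(l+1)(l+2)>C_0$, and put $n'=l+\max_j m_j$. We require the derivatives of $f$ of order less than $n'$ to vanish at all zeros of $U-z$. Then $f_1=f/(U-z)$ satisfies $f_1^{(i)}=O(|\eta|^{l-i})$ for $i\le l$. Near $y_0$ the equation
\[ \vp(y)=\int_{y_0}^y(y-y')\bigl((k^2+q)\vp-f_1\bigr)(y')\dd y' \]
is solved by contraction in the norm $\sup|\eta|^{-l-2}|\vp|$. Differentiating, we find $\vp^{(i)}=O(|\eta|^{l+2-i})$ for $i\le l+2$. So $\vp\in C^{l+1}$ near $y_0$, and $\vp(y_0)=0$.

Continue these local solutions by the differential equation. We require those coming from neighbouring zeros to coincide, and the Dirichlet condition to hold at the ends of $I$. These are finitely many continuous linear conditions on $f$. When they hold, $g=k^2\vp-\vp''$ belongs to $C^n(I)$, depends boundedly on $f$, and satisfies $G_kg=\vp$ and $(L_k-z)g=f$.
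\end{proof}

\begin{theorem}\label{th2}
$\mathrm{(i)}$ For $k\ge k_0$ and all $f\in C^2(I)$,
\[ \|\psi(\tau)\|_{H^1}\lesssim k^4(1+\tau)^{-\gamma}\|f\|_{C^2}. \]

$\mathrm{(ii)}$ For each $k\ge1$ there are an integer $n$ and a closed subspace $\mathcal F_k\subset C^n(I)$ of finite codimension such that for $f\in\mathcal F_k$
\[ (1+\tau)\|\psi(\tau)\|_{H^1}+(1+\tau)^2\|\psi(\tau)\|\le C_k\|f\|_{C^n}, \]
and $e^{i\tau U}e^{-i\tau L_k}f$ has a limit in $L^2(I)$ as $\tau\to+\infty$.

$\mathrm{(iii)}$ Let $k\ge1$, $f\in C(I)$, and let $f(y_0)\ne0$ at an exceptional point $y_0$ of order $m$. Then $\limsup_{\tau\to+\infty}\tau^{3/(2m)}\|\psi(\tau)\|_{H^1}>0$.
\end{theorem}

\begin{proof}
(i) Normalize $k^2\|f\|_{C^2}=1$. Put $\nu_j=1$ if $y_j$ is an interior point of order $2$, and $\nu_j=0$ otherwise. Let $\nu$ be the function equal to $\nu_j$ on $I_j$. For each $j$ with $\nu_j=1$ fix a cutoff $\chi_j$ supported inside $I_j$ and equal to $1$ near $y_j$. Define
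\[ \phi=\sum_{\nu_j=1}\frac{f(y_j)}{U''(y_j)}\chi_j,\qquad Q=k^2\phi-\phi'',\qquad F=f-U''\phi-(U-c)Q . \]
Then \eqref{split} holds, and $f-U''\phi$ vanishes at the points $y_j$ with $\nu_j=1$. It follows that $|\partial_y^a\partial_c^bF|\lesssim\rho^{\nu-a}\mu^{-b}$ for $a+b\le2$.

The operator $\mu^{-\beta}T\mu^\beta-T$ has the form $a_1\partial_y+a_0$ with $|a_1|\lesssim\beta/\rho$ and $|a_0|\lesssim\beta/\rho^2$, for $0\le\beta\le1$. Its norm from $X$ to $X^*$ is thus $O(\beta)$. By \eqref{high} and \eqref{w2} there is a $\beta_0\in(0,1/4)$ such that for $0\le\beta\le\beta_0$
\[ \|\vp\|_{[\mu^{-\beta}]}\lesssim\|F\|_{[\rho^2\mu^{-1-\beta}]}\lesssim\Omega_\beta:=\|\rho^{\nu+1}\mu^{-1-\beta}\| . \]
Using Lemma \ref{deriv} with $n=1$ and the inequality $\mu^{-1}\lesssim d^{\beta-1}\mu^{-\beta}$, we obtain
\[ A\lesssim\Omega_\beta,\qquad B\lesssim d^{\beta-1}\Omega_\beta . \]
Let $\gamma_j=(\nu_j+3/2)/m_j$. This number equals $3/(2m_j)\le3/4$ at an exceptional point, and $5/4$ or $3/2$ at the other points. Integrating with the help of \eqref{scales}, we find
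\[ \Omega_\beta\lesssim1+\sum_j|c-c_j|^{\gamma_j-1-\beta}. \]

If there are no exceptional points, take $\beta=\beta_0$. Then $A\lesssim1$ and $B\lesssim d(\xi)^{\beta_0-1}$. Estimate \eqref{int1} with $\chi=\chi_0$ and $1<p<1/(1-\beta_0)$ gives $\|J_{\chi_0}\|_{H^1}\lesssim k^2/\tau$.

Otherwise take $\beta=0$. Then $A\lesssim d(\xi)^{\gamma-1}$ and $B\lesssim d(\xi)^{\gamma-2}$. Split $\chi_0$ by a dyadic partition of unity about the points $c_j$. One bounded piece is supported where $d(\xi)\lesssim1/\tau$, and its contribution is at most a constant times $\int_{d\lesssim1/\tau}A\dd\xi\lesssim\tau^{-\gamma}$. For each dyadic $\lambda\ge1/\tau$ there are boundedly many other pieces $\chi$. Each is supported in an interval of length $O(\lambda)$ on which $d\asymp\lambda$, and has $|\chi|+\lambda|\chi'|\lesssim1$. By \eqref{int1} with $p=2$ it contributes $O(k^2\tau^{-1}\lambda^{\gamma-1})$. The sum over $\lambda$ is $O(k^2\tau^{-\gamma})$. In both cases (i) follows from \eqref{repr}.

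(ii) Here the constants depend on $k$. Let $d_\Sigma=\operatorname{dist}(c,\Sigma)\le d$, and let $N$ be as in Proposition \ref{power}. Put $\mathsf p(c)=\prod_{z\in\Sigma}(c-z)^M$, where $M\ge3N+6$ and $M$ exceeds the orders of the poles of the resolvent in $\C_+$. By Lemma \ref{division}, on a closed subspace $\mathcal F_k$ of finite codimension in some $C^n(I)$ we have $f=\mathsf p(L_k)g$ with $\|g\|_{C^3}\lesssim\|f\|_{C^n}$. Then \eqref{split} holds with
\[ F=\mathsf p(c)g,\qquad Q=\frac{\mathsf p(L_k)-\mathsf p(c)}{L_k-c}\,g, \]
and $(L_k-c)^{-1}f$ is holomorphic in $\C_+$.

Let $\|f\|_{C^n}=1$. For $l\le2$ we have $\|(D+\theta)^lF\|_{[\rho^2/\mu]}\lesssim d_\Sigma^{M-l-1}$. Lemma \ref{deriv} now gives successively
\[ \|D^l\vp\|_X\lesssim d_\Sigma^{M-(l+1)(N+1)}\lesssim d^3,\qquad l=0,1,2 . \]
Also $\|F\|+\|\partial_cF\|\lesssim d^3$. So the right hand side of \eqref{int2} is bounded, and \eqref{repr} yields the required estimate. The limit exists by \eqref{duhamel}.

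(iii) Suppose that $\|\psi(\tau)\|_{H^1}=o(\tau^{-3/(2m)})$. Then the integral \eqref{laplace} defines a function $\vp$ holomorphic in $\C_+$ with values in $H^1$. It satisfies the boundary condition. The equation $(U-c)(k^2\vp-\vp'')+U''\vp=f$ holds for large $\Im c$, and hence in all of $\C_+$. At $c=U(y_0)+i\sigma^m$ we have $\|\vp\|_{H^1}=o(\sigma^{3/2-m})$ as $\sigma\downarrow0$, because $3/(2m)<1$. Put
\[ \Phi_\sigma(z)=\sigma^{m-2}\vp(y_0+\sigma z),\qquad V_\sigma(z)=\sigma^{-m}\bigl(U(y_0+\sigma z)-U(y_0)\bigr). \]
Then $\|\Phi_\sigma'\|_{L^2}=\sigma^{m-3/2}\|\vp'\|\to0$, and
\[ (V_\sigma-i)(\sigma^2k^2\Phi_\sigma-\Phi_\sigma'')+V_\sigma''\Phi_\sigma=f(y_0+\sigma z). \]
Since $\Phi_\sigma-\Phi_\sigma(0)\to0$ locally uniformly, we conclude that
\[ \Phi_\sigma(0)\bigl(V_\sigma''+\sigma^2k^2(V_\sigma-i)\bigr)\to f(y_0) \]
in the sense of distributions. If $y_0$ is an end of $I$, then $\Phi_\sigma(0)=0$. If $m\ge3$, the bracket tends to a nonzero multiple of $z^{m-2}$, so $\Phi_\sigma(0)$ converges and the constant $f(y_0)$ is a multiple of $z^{m-2}$. In either case $f(y_0)=0$, a contradiction.
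\end{proof}

Assertion (ii) is the Proposition of the Introduction. To obtain the second Theorem there, write $\omega_0=\sum_{k\ne0}e^{ikx}f_k$ and require that $f_k,\overline{f_{-k}}\in\mathcal F_k$ for $1\le k<k_0$. For large $n$ this defines a closed subspace of finite codimension in $\cH^n$. By (ii), the velocity of these harmonics is $O(t^{-1})$. By (i), the velocity of a harmonic with $|k|\ge k_0$ is at most $C|k|^5(1+t)^{-\gamma}\|f_k\|_{H^3}$ in $L^2$. We sum the squares and take $n\ge8$. The exactness follows from (iii), since the data vanishing on the line $y=y_0$ form a subspace of infinite codimension.

\begin{remark}
Analyticity is essential only in Section 2. Estimate \eqref{high}, the first assertion of Theorem \ref{th1}, and assertions (i) and (iii) of Theorem \ref{th2} hold with the same proofs for any $U\in C^\infty(I)$ whose critical points have finite order.
\end{remark}

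\begin{thebibliography}{99}

\bibitem{BCJ} R. Beekie, S. Chen and H. Jia. Optimal linear inviscid damping and vorticity depletion for non-monotonic shear flows, arXiv:2610.08912.

\bibitem{BG1} D. Bian and E. Grenier. Asymptotic behavior of solutions of the linearized Euler equations near a shear layer, arXiv:2403.13549.

\bibitem{BG2} D. Bian and E. Grenier. Singularities of Rayleigh equation, arXiv:2408.00977.

\bibitem{BM} F. Bouchet and H. Morita. Large time behavior and asymptotic stability of the 2D Euler and linearized Euler equations, \emph{Physica D} \textbf{239} (2010), 948--966.

\bibitem{Dr} L. van den Dries. \emph{Tame Topology and O-minimal Structures}. (Cambridge University Press, 1998).

\bibitem{DM} L. van den Dries and C. Miller. On the real exponential field with restricted analytic functions, \emph{Israel J. Math.} \textbf{85} (1994), 19--56.

\bibitem{Fad} L. D. Faddeev. On the theory of the stability of stationary plane-parallel flows of an ideal fluid, \emph{Zap. Nauchn. Sem. LOMI} \textbf{21} (1971), 164--172.

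\bibitem{GNRS} E. Grenier, T. Nguyen, F. Rousset and A. Soffer. Linear inviscid damping and enhanced viscous dissipation of shear flows by using the conjugate operator method, \emph{J. Funct. Anal.} \textbf{278} (2020), 108339.

\bibitem{How} L. N. Howard. Note on a paper of John W. Miles, \emph{J. Fluid Mech.} \textbf{10} (1961), 509--512.

\bibitem{IIJ} A. Ionescu, S. Iyer and H. Jia. On the stability of shear flows in bounded channels, II: non-monotonic shear flows, \emph{Vietnam J. Math.} \textbf{52} (2024).

\bibitem{JW} M. J\'ez\'equel and J. Wang. Orr--Sommerfeld equation and complex deformation, arXiv:2503.22274.

\bibitem{LRWZ} H. Li, S. Ren, Y. Wang and G. Zhang. Instability of shear flows with neutral embedded eigenvalues, arXiv:2602.07807.

\bibitem{LZ} Z. Lin and C. Zeng. Instability, index theorem, and exponential trichotomy for linear Hamiltonian PDEs, \emph{Mem. Amer. Math. Soc.} \textbf{275} (2022), No. 1347.

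\bibitem{MS} J. M\"uller and A. Strohmaier. The theory of Hahn-meromorphic functions, a holomorphic Fredholm theorem, and its applications, \emph{Anal. PDE} \textbf{7} (2014), 745--770.

\bibitem{Rom} R. Romanov. Estimates of solutions of linear Boltzmann equation at large time and spectral singularities, arXiv preprint (July 2010).

\bibitem{RS} S. I. Rosencrans and D. H. Sattinger. On the spectrum of an operator occurring in the theory of hydrodynamic stability, \emph{J. Math. and Phys.} \textbf{45} (1966), 289--300.

\bibitem{Step} S. A. Stepin. The Rayleigh hydrodynamical problem: a theorem on eigenfunction expansion and the stability of plane-parallel flows, \emph{Izv. Math.} \textbf{60} (1996), No. 6, 1293--1316.

\bibitem{WZZ1} D. Wei, Z. Zhang and W. Zhao. Linear inviscid damping for a class of monotone shear flow in Sobolev spaces, \emph{Comm. Pure Appl. Math.} \textbf{71} (2018), 617--687.

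\bibitem{WZZ2} D. Wei, Z. Zhang and W. Zhao. Linear inviscid damping and vorticity depletion for shear flows, \emph{Ann. PDE} \textbf{5} (2019), Paper No. 3.

\bibitem{WZZ3} D. Wei, Z. Zhang and W. Zhao. Linear inviscid damping and enhanced dissipation for the Kolmogorov flow, \emph{Adv. Math.} \textbf{362} (2020), 106963.

\bibitem{WZZhu} D. Wei, Z. Zhang and H. Zhu. Linear inviscid damping for the $\beta$-plane equation, \emph{Comm. Math. Phys.} \textbf{375} (2020), 127--174.

\end{thebibliography}
\end{document}
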